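\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\fB}{\mathfrak B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
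\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Nef classes and the Novikov conjecture]{Nef classes and their application to the Novikov conjecture for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we use nef divisor classes and their linear systems to study countable subgroups of the group $\Bir(X)$ of birational transformations of a complex variety $X$ of any dimension. We show that every sufficiently diffuse probability measure on such a group admits a Lipschitz function of large variance.

As an application, we prove the strong Novikov conjecture with coefficients for all countable subgroups of $\Bir(X)$, with no discreteness assumption. This covers the Cremona groups and the polynomial automorphism groups in every dimension.
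\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

According to the Novikov conjecture, the higher signatures of a closed oriented manifold depend only on its oriented homotopy type. For manifolds with fundamental group $\Gamma$, it is a consequence of the strong Novikov conjecture, which is the injectivity of the Baum--Connes assembly map
$$
\mu_{\Gamma,A}:K_*^{\mathrm{top}}(\Gamma;A)\longrightarrow K_*(A\rtimes_r\Gamma)
$$
for $A=\C$. A recent construction \cite{OAI} shows that the strong Novikov conjecture fails for some finitely generated groups. It is therefore a real restriction on a group, and one would like to know which transformation groups obey it.

For Lie groups the answer came in two steps. Kasparov \cite{Kas} treated discrete subgroups. Guentner, Higson and Weinberger \cite{GHW} then removed the discreteness assumption and treated all countable linear groups.

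For infinite-dimensional transformation groups, the study began with Connes' theorem on Gelfand--Fuchs classes \cite{Con}. Gong, Wu and Yu \cite{GWY} and Gong, Wu, Xie and Yu \cite{GWXY} proved the rational strong Novikov conjecture for subgroups of $\Diff(M)$, with $M$ closed, that are discrete in an averaged sense. Deng and Tian \cite{DT} weakened the discreteness condition by means of higher-order jets, and obtained the integral statement. In these three works the group moves a Riemannian metric, and the hypothesis is that the resulting orbit map is a coarse embedding into an $L^p$-space of metrics. Compactness of $M$ provides the upper bound for this map, and discreteness provides the lower bound.

In this paper we take the second step for the infinite-dimensional transformation groups of algebraic geometry. For an irreducible complex variety $X$, let $\Bir(X)$ be the group of its birational transformations. The basic case is the Cremona group $\Bir(\PP^n)$, which contains $\GL_n(\C)$ and the group $\Aut(\C^n)$ of polynomial automorphisms. A birational transformation is a diffeomorphism only between Zariski open sets, and its derivatives are in general unbounded. So neither of the two bounds above is available. Note that some substitute for compactness is necessary, since every countable group acts freely on a noncompact surface.

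We replace the Riemannian metric by a polarization, and the space of metrics by the cone of nef classes on all birational models of $X$. For surfaces this cone lies over an infinite-dimensional hyperbolic space \cite{Can11}. In higher dimension it has been used to study the degrees of the iterates of one map \cite{DF}, but we know of no embedding of it into a Banach space to which the results of \cite{Yu00,STY,KY,TY} apply. We prove instead a weaker statement, in which the map is allowed to depend on a probability measure on the group. Call a group \emph{spreading} if each probability measure with small enough atoms admits a Lipschitz function of large variance (Definition \ref{def:spread}). The heart of the paper is the proof that countable subgroups of $\Bir(X)$ are spreading (Theorem \ref{thm:spread}).

Two Hilbert structures enter this proof. The first comes from the Hodge index theorem. It sees only part of a nef class, but a volume inequality (Lemma \ref{lem:bol}) shows that this part is enough to place the linear systems of all the relevant classes, almost canonically, in one vector space. The second comes from orthogonal projections onto these linear systems, for a suitably balanced inner product. Together they reduce the problem to transformations of bounded degree, where Weil's regularization theorem and \cite{GHW} apply. The passage from spreading to the assembly map is a variant of the dual Dirac method, in the spirit of \cite{Hig,KY}, and we prove it in full.

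Our main result is as follows.

\begin{thm}\label{thm:main}
Let $X$ be an irreducible complex algebraic variety of any dimension, and let $\Gamma<\Bir(X)$ be any countable subgroup. Then the assembly map
$$
\mu_{\Gamma,A}:K_*^{\mathrm{top}}(\Gamma;A)\longrightarrow K_*(A\rtimes_r\Gamma)
$$
is injective for every $\Gamma$-$C^*$-algebra $A$. In particular, $\Gamma$ satisfies the strong Novikov conjecture and the Novikov conjecture.

Moreover, the coarse assembly map of $\Gamma$, for a proper left-invariant metric, is injective.
\end{thm}

The same holds for geometrically irreducible varieties over any field of characteristic zero, because $X$ and $\Gamma$ are then defined over a countable field, which embeds in $\C$. To our knowledge, the strong Novikov conjecture was open for finitely generated subgroups of $\Bir(\PP^n)$, and already of $\Aut(\C^n)$, for each $n\geq3$.

The rest of the paper has four sections. Section 2 introduces spreading groups and the orbit map, and deals with bounded degree. Section 3 proves that birational groups are spreading. Section 4 contains the $K$-theory and the proof of Theorem \ref{thm:main}. Section 5 gives examples.

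\section{Spreading groups and the orbit map}

In this section, we define spreading groups and record what the failure of spreading says about maps into Hilbert spaces. We then construct the orbit map of a birational group, and show that such a failure cannot occur among transformations of bounded degree.

\subsection{Spreading groups}

Let $\Gamma$ be a countable group. The letter $S$ always denotes a finite symmetric subset containing $1$. Two points $y,y'$ are at $S$-distance at most $L$ if $y'\in yS^L$. A function $f:\Gamma\to\R$ is \emph{$S$-Lipschitz} if $|f(ys)-f(y)|\le1$ for all $y\in\Gamma$ and $s\in S$. All probability measures on $\Gamma$ are finitely supported. Following Alon, Boppana and Spencer \cite{ABS}, put
$$
\spr_S(\nu):=\sup\{\Var_\nu f: f\text{ is $S$-Lipschitz}\}.
$$
This quantity does not change when $\nu$ is translated on the left.

\begin{defn}\label{def:spread}
The group $\Gamma$ is \emph{spreading} if for every $S$ and every $C>0$ there is an integer $R\geq 1$ such that $\spr_S(\nu)>C$ for each probability measure $\nu$ whose atoms all have mass at most $1/R$.
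\end{defn}

\begin{lem}\label{lem:conc}
Let $G\subseteq\Gamma$, and let $F$ be a map from $G$ to the unit ball of a real Hilbert space. Suppose that $\|F(y)-F(y')\|\le\eta$ whenever $y,y'\in G$ are at $S$-distance at most $L$. Then, for every probability measure $\nu$,
$$
\iint_{G\times G}\|F(y)-F(y')\|\,d\nu\,d\nu\ \le\ \frac{4\pi\spr_S(\nu)}{L^2}+4|S|^L\eta .
$$
\end{lem}

\begin{proof}
We may assume that $G\subseteq\supp\nu$ and that the Hilbert space is finite-dimensional. The angle between the vectors $(F(y),1)$ and $(F(y'),1)$ lies between $\frac12\|F(y)-F(y')\|$ and $\|F(y)-F(y')\|$. A uniformly random linear hyperplane separates them with probability equal to this angle divided by $\pi$. It splits $G$ into two sets $G^+$ and $G^-$.

Let $G'$ be the set of points of $G^+$ within distance $L$ of $G^-$. Then $\mathbb E\,\nu(G')\le|S|^L\eta/\pi$. The function $\min(L,\operatorname{dist}(\cdot,G^-))$ is $S$-Lipschitz, and its variance is at least $L^2\nu(G^-)\nu(G^+\setminus G')$. Hence
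$$
\nu(G^+)\nu(G^-)\le \spr_S(\nu)/L^2+\nu(G').
$$
The expectation of the left side is at least $1/(4\pi)$ times the double integral.
\end{proof}

We shall argue by contradiction, using the following language. A sequence $(\nu_i)$ of probability measures is \emph{concentrated} if $\sup_i\spr_S(\nu_i)<\infty$ for some $S$. Thus $\Gamma$ fails to be spreading exactly when it carries a concentrated sequence whose largest atoms tend to zero.

When such a sequence is fixed, we suppress the index $i$. Constants do not depend on $i$, and $o(1)$ refers to $i\to\infty$. A \emph{large set} is a set $G\subseteq\supp\nu$ with $\nu(G)=1-o(1)$. Estimates for $y\in G$ are uniform in $y$. An estimate holds \emph{for neighbours} $y,y'\in G$ if, for each fixed $g\in\Gamma$, it holds uniformly over the pairs $y,y'\in G$ with $y'=yg$. Letting first $i$ and then $L$ tend to infinity in Lemma \ref{lem:conc}, we get the following.

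\begin{lem}\label{lem:asym}
Let $\nu$ be a concentrated sequence and $G$ a large set. Let $F$ be a map from $G$ to a real Hilbert space, with norm bounded by a constant. If $\|F(y)-F(y')\|=o(1)$ for neighbours, then $\iint_{G\times G}\|F(y)-F(y')\|\,d\nu\,d\nu=o(1)$.
\end{lem}

\subsection{Nef classes and the orbit map}

From now until the end of Section 3, $\Gamma<\Bir(X)$ is countable and $n=\dim X\ge1$. We may take $X$ smooth and projective. We let $\Gamma$ act on the left on the function field $\cK=\C(X)$. For a divisor $D$ on a model $Y$ of $\cK$, we regard $H^0(Y,D)$ as a subspace of $\cK$.

Let $\cN$ be the direct limit, under pullback, of the real N\'eron--Severi spaces $N^1(Y)_\R$ of the smooth projective models $Y$ of $\cK$. Finitely many classes always live on a common model. Intersection numbers and volumes, and the nef, big and pseudoeffective cones, are compatible with pullback. They are therefore defined on $\cN$, and $\Gamma$ preserves them. Write $a\preceq b$ if $b-a$ is pseudoeffective. We use the following standard facts; see \cite[\S1.6, \S2.2 and \S11.4]{Laz}.

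\begin{itemize}
\item[(N1)] The intersection with $n-1$ nef classes is monotone for $\preceq$. For nef $a,b$ we have $a^j\cdot b^{n-j}\ge\min(a^n,b^n)$, by the Khovanskii--Teissier inequalities.
\item[(N2)] (Siu's inequality.) If $a,b$ are nef and $b^n>0$, then $a\preceq n\,\dfrac{a\cdot b^{n-1}}{b^n}\,b$.
\item[(N3)] (Hodge index theorem.) If $n\ge2$ and $b$ is ample on $Y$, then
$$
\|\xi\|_b^2:=2(\xi\cdot b^{n-1})^2/b^n-\xi^2\cdot b^{n-2}
$$
defines a Euclidean norm on $N^1(Y)_\R$. Both $(\xi\cdot b^{n-1})^2/b^n$ and $|\xi^2\cdot b^{n-2}|$ are at most $\|\xi\|_b^2$.
\item[(N4)] For a $\Q$-divisor $D$, the numbers $n!\,h^0(kD)/k^n$ tend to $\vol(D)$ along sufficiently divisible $k$. The volume is continuous on $N^1(Y)_\R$, monotone for $\preceq$, positive exactly on big classes, and equal to $a^n$ if $a$ is nef. A big $\Q$-divisor is $\Q$-linearly equivalent to an effective one. By Fujita's theorem, $\vol(a)=\sup\{\theta^n:\theta\in\cN\text{ nef},\ \theta\preceq a\}$ for big $a$.
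\end{itemize}

\begin{constr}
Fix an embedding $X\subseteq\PP^m$, a hyperplane section $H$ at infinity, and the affine coordinates $x_1,\dots,x_m\in\cK$. Let $\alpha\in\cN$ be the class of $H$. The \emph{orbit map} is
$$
\Gamma\longrightarrow\cN,\qquad y\longmapsto y\alpha .
$$
Each $y\alpha$ is nef, with $(y\alpha)^n=\alpha^n>0$. The \emph{degree} of $g$ is $\deg g:=g\alpha\cdot\alpha^{n-1}$. Equivalently, $\deg g=D_g\cdot H^{n-1}$, where $D_g$ is the least effective divisor on $X$ that bounds the poles of $gx_1,\dots,gx_m$. By (N2), for each $g$ there is a constant $c_g$ with
\begin{equation}\label{eq:lip}
c_g^{-1}\,y\alpha\preceq yg\alpha\preceq c_g\,y\alpha\qquad\text{for all }y\in\Gamma .
\end{equation}
By (N1) and (N2), $c_g$ can be bounded in terms of $\deg g$.
\end{constr}

The orbit map is in general far from proper. For example, it is constant on $\mathrm{PGL}_{n+1}(\C)$ when $X=\PP^n$.

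\subsection{Transformations of bounded degree}

For $d\ge1$, put $L_d=H^0(X,dH)$ and
$$
\Gamma_d:=\{g\in\Gamma:\ gx_j=p_j/p_0\ (1\le j\le m)\text{ for some }p_0,\dots,p_m\in L_d,\ p_0\ne0\}.
$$
Elements of $\Gamma_d$ have degree at most $dH^n$. Conversely, $\deg g\le d$ implies $g\in\Gamma_d$. Indeed, a finite linear projection $X\to\PP^n$ maps a prime divisor of degree $e$ onto a hypersurface of degree at most $e$. Pulling these hypersurfaces back, we see that $D_g$ is bounded by a member of $|dH|$, which gives $p_0$.

The next lemma is an elementary version of the Zariski topology on birational groups; compare \cite{BF}.

\begin{lem}\label{lem:top}
There is a topology on $\Gamma$, invariant under right translations, in which each $\Gamma_d$ is closed and Noetherian.
\end{lem}

\begin{proof}
Let $\Gamma$ act diagonally on $\cK_N=\C(X^N)$. Take the coarsest topology in which all the sets
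\begin{equation}\label{eq:closed}
\Big\{g\in\Gamma:\ \sum_{l=1}^r c_l\cdot g(b_l)=0\Big\},\qquad N,r\ge1,\quad b_l,c_l\in\cK_N,
\end{equation}
are closed. This family of sets is invariant under right translations.

We have $g\in\Gamma_d$ exactly when the equations $p_j-p_0\cdot gx_j=0$ have a nonzero solution in $L_d^{m+1}$. This says that $N=\dim L_d^{m+1}$ vectors of $\cK^m$ are linearly dependent over $\C$, and their entries have the form $c\cdot g(b)$ with $b,c$ independent of $g$. Now $N$ vector-valued rational functions are linearly dependent exactly when the $Nm\times N$ matrix of their values at the generic point of $X^N$ has rank less than $N$. The vanishing of a minor is a condition of the form \eqref{eq:closed}. So $\Gamma_d$ is closed.

For each $g\in\Gamma_d$ choose one solution $p(g)\in L_d^{m+1}$. In \eqref{eq:closed} we may clear denominators and take the $b_l$ to be polynomials in the coordinates of the $N$ factors. Substitute $gx_j=p_j/p_0$ in each factor and multiply by powers of the copies of $p_0$. The condition becomes a system of polynomial equations in $p(g)$. Hence every closed subset of $\Gamma_d$ is the preimage under $p$ of an algebraic set, and $\Gamma_d$ is Noetherian.
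\end{proof}

We also need the fact that \emph{a subgroup $\Lambda<\Gamma$ of bounded degree has property A}. By Weil's regularization theorem \cite{Wei} (see also \cite[\S2]{Can14}), such a group has a subgroup of finite index that embeds in a connected complex algebraic group. By Chevalley's theorem, the latter is an extension of an abelian variety by a linear group. Countable linear groups are exact \cite{GHW}, and exactness passes to extensions \cite{KW}. So $\Lambda$ is exact, which is equivalent to property A \cite{Oza}. We use it in the following form, obtained by working in each left coset of $\Lambda$. For a finite set $T\subseteq\Lambda$ and $\eta>0$, there are a finite set $T'$ and unit vectors $\xi_z\in\ell^2(\Gamma)$, $z\in\Gamma$, with
\begin{equation}\label{eq:A}
\supp\xi_z\subseteq zT',\qquad\|\xi_z-\xi_{zt}\|\le\eta\quad(t\in T).
\end{equation}

\begin{prop}\label{prop:bounded}
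If $(\nu_i)$ is a concentrated sequence whose largest atoms tend to zero, then $\nu_i(\Gamma_d)\to0$ for every $d$.
\end{prop}

\begin{proof}
Suppose not. Take a limit $\bar\nu(Z)=\lim\nu_i(Z)$ along a nonprincipal ultrafilter, such that $\bar\nu(\Gamma_d)>0$. It is a finitely additive probability measure on all subsets of $\Gamma$. Call $Z$ \emph{null} if $\bar\nu(Zg)=0$ for all $g$. By Lemma \ref{lem:top}, there is a minimal closed set $Z\subseteq\Gamma_d$ that is not null.

If $Zg\cap Zg'$ is not null, minimality shows that it equals both $Zg$ and $Zg'$. So distinct right translates of $Z$ meet in null sets. The sum $\beta$ of the measures of the distinct translates therefore satisfies $0<\beta\le1$. The group $\Lambda=\{g:Zg=Z\}$ lies in $Z^{-1}Z$. By \eqref{eq:lip} it has bounded degree, so \eqref{eq:A} applies to it.

Let $\spr_S(\nu_i)\le C$, and fix $L\geq1$ and $\eta>0$. Choose distinct translates $Zg_1,\dots,Zg_r$ whose union $P$ has $\bar\nu(P)>\beta-\eta$. The set $PS^L$ is also a finite union of translates, so $\bar\nu(PS^L\setminus P)<\eta$. Let $P_0$ be obtained from $P$ by removing the finitely many null sets
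$$
Zg_j\cap Zg_{j'}g^{-1},\qquad g\in S^L,\quad Zg_jg\ne Zg_{j'} .
$$
Each $y\in P_0$ lies in exactly one $Zg_j$, and we put $z(y)=yg_j^{-1}$. If $y,y'\in P_0$ are at $S$-distance at most $L$, then $z(y)^{-1}z(y')$ belongs to the finite set $T=\Lambda\cap\bigcup_{j,j'}g_jS^Lg_{j'}^{-1}$.

Take $\xi$ as in \eqref{eq:A}. On $G=P_0\cup(\Gamma\setminus PS^L)$ define $F(y)=\xi_{z(y)}$ for $y\in P_0$, and $F(y)=0$ otherwise. This map satisfies the hypothesis of Lemma \ref{lem:conc}, and $\bar\nu(G)>1-\eta$. For $y\in P_0$, the vector $F(y')$ is orthogonal to $F(y)$ for all but a bounded number of $y'\in G$. Since the atoms tend to zero, Lemma \ref{lem:conc} gives in the limit
$$
(\beta-\eta)(1-\eta)\le4\pi C/L^2+4|S|^L\eta .
$$
This is false if we take $L$ large and then $\eta$ small.
\end{proof}

\section{Linear systems and maps into Hilbert spaces}

In this section, we extend Lemma \ref{lem:asym} from Hilbert spaces to nef classes, with estimates that do not depend on the model on which the classes live. We then apply the result to truncations of the orbit map and prove that $\Gamma$ is spreading.

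\subsection{A volume inequality}

The following lemma says that a nef class which is close to $b$ in the norm $\|\cdot\|_b$ is almost dominated by $b$. It is a quantitative algebraic analogue of one part of Bol's theorem on convex bodies \cite{Bol}. Unlike the Diskant inequality of \cite{BFJ}, it does not involve $a^n$, and this is essential for us. The proof follows the method of the algebraic Morse inequalities.

\begin{lem}\label{lem:bol}
Let $n\ge2$, and let $a,b$ be nef classes with $b^n>0$. Put $\rho=a\cdot b^{n-1}/b^n$ and $\delta=\rho^2b^n-a^2\cdot b^{n-2}$. Then, for $s>\rho$,
$$
\vol(sb-a)\ \ge\ (s-\rho)^n\,b^n-\binom n2\,\delta\,s^{n-2}.
$$
In particular, if $a\cdot b^{n-1}$ and $a^2\cdot b^{n-2}$ are both $(1+o(1))b^n$, then $a\preceq(1+o(1))b$.
\end{lem}

\begin{proof}
By continuity and homogeneity, we may assume that $s$ is rational and that $a,b$ are very ample divisors on a model $Y$. Choose smooth irreducible subvarieties $Y=Y_n\supset\dots\supset Y_1$, each cut out in the previous one by a member of $|b|$. For a large divisible integer $k$ and integers $0\le j\le sk$, put
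$$
\varphi_d(j)=h^0(Y_d,jb-ka)-h^1(Y_d,jb-ka).
$$
The long exact sequence of restriction gives $\varphi_d(j)\ge\varphi_d(j-1)+\varphi_{d-1}(j)$. Kodaira vanishing gives $\varphi_d(0)=0$ for $d\ge2$. Hence
\begin{equation}\label{eq:sum}
\varphi_d(j)\ge\sum_{l=1}^j\varphi_{d-1}(l)\qquad(d\ge3).
\end{equation}

On the surface $Y_2$, the divisor $D=jb-ka$ has $D^2=(j-k\rho)^2b^n-k^2\delta$. By Riemann--Roch and Serre duality,
$$
\varphi_2(j)=\tfrac12D^2-h^0(Y_2,K_{Y_2}-D)+O(k).
$$
A line bundle of degree $e$ on $Y_1$ has at most $(e+1)_+$ independent sections. Therefore
$$
h^0(Y_2,K_{Y_2}-D)\le\sum_{l\ge0}h^0(Y_1,K_{Y_2}-D-lb)\le\tfrac12(k\rho-j)_+^2\,b^n+O(k).
$$
It follows that $\varphi_2(j)\ge\frac12(j-k\rho)_+^2b^n-\frac12k^2\delta-O(k)$, uniformly in $j$. Applying \eqref{eq:sum} $n-2$ times, we obtain
$$
h^0\big(Y,k(sb-a)\big)\ge\varphi_n(sk)\ge k^n\Big(\frac{(s-\rho)^nb^n}{n!}-\frac{\delta s^{n-2}}{2\,(n-2)!}\Big)-O(k^{n-1}).
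$$
Let $k\to\infty$. The last assertion holds because a class of positive volume is big.
\end{proof}

\subsection{Families of subspaces}

For subspaces $U,U'$ of a finite-dimensional complex vector space $W$, consider the metric
$$
\Delta(U,U')=\dim U+\dim U'-2\dim(U\cap U').
$$
For any inner product, the orthogonal projections satisfy $\|P_U-P_{U'}\|_{\mathrm{HS}}^2\le\Delta(U,U')$; this comparison underlies the construction of dimension expanders in \cite{LZ}. To reverse it on average, we use a Harder--Narasimhan filtration and the argument of Kempf and Ness \cite{KN}.

\begin{lem}\label{lem:sub}
Let $(G,\nu)$ be a finite probability space, and let $U_y\subseteq W$, $y\in G$, be subspaces. There is a map $F$ from $G$ to a real Hilbert space with $\|F(y)\|^2=\dim U_y$ and $\|F(y)-F(y')\|^2\le\Delta(U_y,U_{y'})$, such that
$$
\iint\Delta(U_y,U_{y'})\,d\nu\,d\nu\le2\iint\|F(y)-F(y')\|^2\,d\nu\,d\nu .
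$$
\end{lem}

\begin{proof}
For a subspace $W'$ put $e(W')=\int\dim(U_y\cap W')\,d\nu$. If $W'\ne0$, call $e(W')/\dim W'\in[0,1]$ its slope.

Suppose first that $W$ is \emph{stable}, which means that every proper nonzero subspace has slope less than the slope $\rho$ of $W$. We claim that $\int P_{U_y}\,d\nu=\rho I$ for some inner product. Fix any inner product and Pl\"ucker vectors $\omega_y$ of $U_y$, and put $\psi(g)=\int\log\|g\omega_y\|\,d\nu$ for $g\in\SL(W)$. Let $A\ne0$ be Hermitian of trace zero, with eigenvalues $\lambda_1\le\dots\le\lambda_d$, and let $A_j$ be the span of the first $j$ eigenvectors. The function $t\mapsto\psi(\exp tA)$ is convex, and its derivative at $+\infty$ is
$$
\sum_j\lambda_j\big(e(A_j)-e(A_{j-1})\big)=\sum_{j<d}(\lambda_{j+1}-\lambda_j)\big(\rho j-e(A_j)\big)>0 .
$$
By convexity and the compactness of the unit sphere, the set $\{A:\psi(\exp A)\le\psi(1)\}$ is bounded. By polar decomposition, $\psi$ attains its minimum at some $g$. Differentiating there shows that $\int P_{gU_y}\,d\nu$ is a scalar, and the trace shows that the scalar is $\rho$. This proves the claim.

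In general, construct $0=W_0\subset\dots\subset W_r=W$ as follows. Equip $W/W_{j-1}$ with the images of the $U_y$. Let $W_j/W_{j-1}$ be a subspace of maximal slope $\rho_j$, and of minimal dimension $d_j$ among these. It is stable for the subspaces $U_y^j=(U_y\cap W_j)/(U_y\cap W_{j-1})$. Also $\rho_{j+1}\le\rho_j$, since otherwise $W_{j+1}/W_{j-1}$ would have slope larger than $\rho_j$. Give each quotient the inner product of the claim, and put $F(y)=\bigoplus_jP_{U_y^j}$, with the Hilbert--Schmidt norm.

The first two assertions follow from $\sum_j\dim U_y^j=\dim U_y$ and $\sum_j\dim(U_y^j\cap U_{y'}^j)\ge\dim(U_y\cap U_{y'})$. Moreover,
$$
\iint\|F(y)-F(y')\|^2\,d\nu\,d\nu=2\sum_jd_j\rho_j(1-\rho_j).
$$
Let $U$ be the last $W_j$ with $\rho_j\ge\frac12$, or $0$ if there is none. Then
$$
\int\Delta(U_y,U)\,d\nu=\sum_jd_j\min(\rho_j,1-\rho_j)\le2\sum_jd_j\rho_j(1-\rho_j),
$$
and the triangle inequality finishes the proof.
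\end{proof}

\subsection{Concentration of nef classes}

We can now prove the analogue of Lemma \ref{lem:asym}.

\begin{prop}\label{prop:nef}
Let $n\ge2$, let $\nu$ be a concentrated sequence, and let $G$ be a large set. Let $\sigma_y\in\cN$, $y\in G$, be nef classes with $\sigma_y^n=1$. Suppose that
\begin{itemize}
\item[(a)] $\sigma_{y'}\preceq C\sigma_y$ for all $y,y'\in G$, where $C$ is a constant;
\item[(b)] $\sigma_{y'}\preceq(1+o(1))\sigma_y$ for neighbours $y,y'\in G$.
\end{itemize}
Then $\sigma_{y'}\preceq4n\,\sigma_y$ on a set of pairs of $\nu\times\nu$-measure $1-o(1)$.
\end{prop}

\begin{proof}
For each $i$ we have finitely many big and nef classes on a common model $Y$. We replace them by ample $\Q$-divisors lying between $(1-o(1))\sigma_y$ and $(1+o(1))\sigma_y$. Then (a) and (b) persist and $\sigma_y^n=1+o(1)$. It suffices to prove the conclusion for these divisors, with $3n$ in place of $4n$.

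{\bf Step one.} We place all the linear systems in one vector space.

Let $\bar\sigma$ be the mean of the $\sigma_y$ for $\nu$ conditioned on $G$. Choose an ample $\Q$-divisor $b$ so close to $\bar\sigma$ that $\frac12\bar\sigma\preceq b\preceq2\bar\sigma$ and $\|b-\bar\sigma\|_b=o(1)$. By (a), each of $b$ and $\sigma_y$ is dominated by a constant multiple of the other. By (N1), the number $b^n$ is bounded above and below, and $\|\sigma_y\|_b$ is bounded.

For neighbours, (b) and (N1) show that $\sigma_y^2\cdot b^{n-2}$, $\sigma_y\cdot\sigma_{y'}\cdot b^{n-2}$ and $\sigma_{y'}^2\cdot b^{n-2}$ agree up to $o(1)$. So do $\sigma_y\cdot b^{n-1}$ and $\sigma_{y'}\cdot b^{n-1}$. Hence $\|\sigma_y-\sigma_{y'}\|_b=o(1)$ for neighbours. By Lemma \ref{lem:asym}, after passing to a smaller large set we have $\|\sigma_y-b\|_b=o(1)$ for all $y\in G$. By (N3),
\begin{equation}\label{eq:hodge}
\sigma_y\cdot b^{n-1}=b^n+o(1),\qquad\sigma_y^2\cdot b^{n-2}=b^n+o(1).
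\end{equation}

By Lemma \ref{lem:bol}, there is a rational multiple $B=(1+o(1))b$ such that $B-\sigma_y$ is big for all $y\in G$. Choose effective $\Q$-divisors $E_y\sim_\Q B-\sigma_y$. For a divisible integer $k$, put
$$
U_y=H^0\big(Y,k(B-E_y)\big)\subseteq H^0(Y,kB),\qquad\theta_{yy'}=B-\max(E_y,E_{y'}),
$$
where the maximum is taken coefficient by coefficient. Then $U_y\cap U_{y'}=H^0(Y,k\theta_{yy'})$. Also $\theta_{yy'}\preceq\sigma_y$ and $\theta_{yy'}\preceq\sigma_{y'}$. By (N4), we can take $k=k_i$ so large that
\begin{equation}\label{eq:rank}
\frac{n!}{k^n}\dim U_y=1+o(1),\qquad\frac{n!}{k^n}\Delta(U_y,U_{y'})=2-2\vol(\theta_{yy'})+o(1)
\end{equation}
for all $y,y'\in G$.

{\bf Step two.} We show that $\vol(\theta_{yy'})\ge1-o(1)$ for neighbours, although the divisors $E_y$ were chosen arbitrarily.

By (b), there is a positive rational $\eta=o(1)$ such that $\sigma_y-(1-\eta)\sigma_{y'}$ is big. Add an effective representative of this divisor to $E_y$, and add an effective representative of $\eta\sigma_{y'}$ to $E_{y'}$. We obtain effective $\Q$-divisors
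$$
D\ge E_y,\qquad D'\ge E_{y'},\qquad D\sim_\Q D'\sim_\Q B-(1-\eta)\sigma_{y'} .
$$
By \eqref{eq:hodge}, $D\cdot b^{n-1}=o(1)$.

Write $l(D-D')=\operatorname{div}(f)$ with $l\ge1$ and $f\in\cK^*$. Pull back to a model $Y'$ over $Y$ on which $f$ is a morphism to $\PP^1$. Let $M$ be $1/l$ times the divisor of zeros of $f$ on $Y'$. Then $M$ is nef, and
$$
0\le M\le D\le D'+M
$$
coefficient by coefficient. So $M\cdot b^{n-1}=o(1)$. Since $M$ is nef, (N2) gives $M\preceq o(1)\,b\preceq o(1)\,\sigma_{y'}$. On $Y'$, the divisor $D'+M$ bounds the pullbacks of both $E_y$ and $E_{y'}$. Hence $H^0(Y',k'(B-D'-M))\subseteq H^0(Y,k'\theta_{yy'})$ for all divisible $k'$, and
$$
\vol(\theta_{yy'})\ge\vol\big((1-\eta)\sigma_{y'}-M\big)\ge1-o(1).
$$

{\bf Step three.} We pass from neighbours to most pairs.

Apply Lemma \ref{lem:sub} to the $U_y$ and to $\nu$ conditioned on $G$, and multiply the resulting map by $(n!/k^n)^{1/2}$. By \eqref{eq:rank} and Step two, Lemma \ref{lem:asym} applies to this map. So the mean of $n!\,k^{-n}\Delta(U_y,U_{y'})$ is $o(1)$. By \eqref{eq:rank}, $\vol(\theta_{yy'})>\frac12$ on a set of pairs of measure $1-o(1)$.

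For such a pair, (N4) gives a nef class $\theta\preceq\theta_{yy'}$ with $\theta^n>\frac12$. By (N1), $\sigma_{y'}\cdot\theta^{n-1}\le\sigma_{y'}^n=1+o(1)$. Then (N2) yields $\sigma_{y'}\preceq3n\,\theta\preceq3n\,\sigma_y$.
\end{proof}

\subsection{Birational groups are spreading}

Proposition \ref{prop:nef} does not apply to the orbit map itself, since the constants in \eqref{eq:lip} are not close to $1$. We therefore truncate the orbit map. In the language of convex bodies, we stretch a very flat body, thicken it slightly, and cut it off by a fixed body. The result remembers the directions of the flat body and forgets its shape.

\begin{thm}\label{thm:spread}
Every countable subgroup $\Gamma<\Bir(X)$ is spreading.
\end{thm}

\begin{proof}
Suppose that $\nu$ is a concentrated sequence whose largest atoms tend to zero.

{\bf Step one.} We choose a centre $\Omega$ for the orbit map.

On $\R^{\supp\nu}$, consider the function
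$$
(t_y)\longmapsto\log\Big[\Big(\sum_ye^{t_y}\,y\alpha\Big)^n\Big]-n\sum_y\nu(y)t_y ,
$$
of the kind familiar from matrix scaling. It does not change when a constant is added to all the $t_y$. On the hyperplane $\sum\nu(y)t_y=0$ it is at least $n\max_yt_y+\log\alpha^n$. So it has a minimum. Let $\Omega=\sum e^{t_y}y\alpha$ at a minimum, normalized by $\Omega^n=1$. Put
$$
r_y=y\alpha\cdot\Omega^{n-1},\qquad a_y=y\alpha/r_y .
$$
The vanishing of the derivatives says that $e^{t_y}r_y=\nu(y)$. Together with (N2) and \eqref{eq:lip}, this gives
\begin{equation}\label{eq:centre}
\Omega=\int a_y\,d\nu(y),\qquad a_y\preceq n\Omega,\qquad a_{yg}\preceq c_g^2\,a_y .
\end{equation}

{\bf Step two.} We show that $a_y^n\to0$ in $\nu$-probability.

Otherwise, along a subsequence, there is a constant $c>0$ with $\nu\{y:a_y^n\ge c\}\ge c$. On this set $r_y^n\le\alpha^n/c$ and $y\alpha\preceq nr_y\Omega$. So any two of its points satisfy
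$$
\deg(y^{-1}y')=y'\alpha\cdot(y\alpha)^{n-1}\le n^n\alpha^n/c .
$$
After a left translation of each $\nu_i$, this contradicts Proposition \ref{prop:bounded}.

If $n=1$, then $a_y^n=1$ and the proof is complete. Let $n\ge2$, and choose a positive $\delta=o(1)$ such that $a_y^n\le\delta^n$ on a large set.

{\bf Step three.} We truncate the classes $a_y$.

Fix a constant $0<\eps<(5n^22^{n+1})^{-1}$. For $t\ge1$, define
$$
\mathcal C_y(t)=\{\theta\in\cN\text{ nef}:\ \theta\preceq\Omega,\ \theta\preceq\eps\Omega+ta_y\},\qquad v_y(t)=\sup_{\theta\in\mathcal C_y(t)}\theta^n .
$$
The set $\mathcal C_y(t)$ is convex, increases with $t$, and contains $\eps\Omega$ and $a_y/n$. Thus $v_y$ is nondecreasing, with values in $[\eps^n,1]$.

Choose $\lambda\to\infty$ and integers $J\to\infty$ with $\lambda^J\le\delta^{-1/2}$. For some $t\in\{1,\lambda,\dots,\lambda^{J-1}\}$, the mean of $v_y(\lambda t)-v_y(t)$ is at most $1/J$. So there is a large set $G$ on which $a_y^n\le\delta^n$ and $v_y(\lambda t)=v_y(t)+o(1)$. For $y\in G$, choose
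$$
\sigma_y\in\mathcal C_y(t)\quad\text{with}\quad\sigma_y^n\ge\eps^n\quad\text{and}\quad\sigma_y^n=v_y(\lambda t)-o(1).
$$

Let $y,y'\in G$ be neighbours. By \eqref{eq:centre}, for large $i$ both $\sigma_y$ and $\sigma_{y'}$ belong to $\mathcal C_y(\lambda t)\cap\mathcal C_{y'}(\lambda t)$, and so does their midpoint. Hence
$$
\sigma_{y'}^n=\sigma_y^n+o(1),\qquad2^{-n}\sum_j\binom nj\,\sigma_{y'}^j\cdot\sigma_y^{n-j}\le\sigma_y^n+o(1).
$$
By (N1), each product $\sigma_{y'}^j\cdot\sigma_y^{n-j}$ is at least $\sigma_y^n-o(1)$. So all of them equal $\sigma_y^n+o(1)$. Lemma \ref{lem:bol} now gives $\sigma_{y'}\preceq(1+o(1))\sigma_y$.

For arbitrary $y,y'\in G$, (N2) gives $\sigma_{y'}\preceq\Omega\preceq n\eps^{-n}\sigma_y$. Therefore Proposition \ref{prop:nef} applies to the classes $\sigma_y$ rescaled to volume one. By Lemma \ref{lem:asym}, applied to $y\mapsto\sigma_y^n$, the ratio of the scaling factors tends to $1$ in $\nu\times\nu$-probability. Thus we can fix $y\in G$ such that
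\begin{equation}\label{eq:most}
\sigma_{y'}\preceq5n\,\sigma_y\qquad\text{for all $y'$ in a large set }G'\subseteq G .
\end{equation}

{\bf Step four.} We derive a contradiction from \eqref{eq:most}.

For $y'\in G$, the midpoint of $\sigma_{y'}$ and $a_{y'}/n$ lies in $\mathcal C_{y'}(t)$. For large $i$, this gives
$$
a_{y'}\cdot\sigma_{y'}^{n-1}\le(\sigma_{y'}+a_{y'}/n)^n\le2^nv_{y'}(t)\le2^{n+1}\sigma_{y'}^n .
$$
By (N2) and \eqref{eq:most}, we get $a_{y'}\preceq5n^22^{n+1}\sigma_y$ for $y'\in G'$.

On the other hand, the positive numbers $m_j=a_y^j\cdot\Omega^{n-j}$ satisfy $m_0=1$ and $m_n\le\delta^n$. So $m_{j+1}\le\delta m_j$ for some $j<n$. The linear form
$$
\ell(\xi)=\xi\cdot a_y^j\cdot\Omega^{n-j-1}/m_j
$$
is monotone, with $\ell(\Omega)=1$ and $\ell(a_y)\le\delta$. Hence $\ell(\sigma_y)\le\eps+t\delta\le\eps+\delta^{1/2}$. Using \eqref{eq:centre}, we conclude that
$$
1=\int\ell(a_{y'})\,d\nu(y')\le5n^22^{n+1}(\eps+\delta^{1/2})+n\big(1-\nu(G')\big)=5n^22^{n+1}\eps+o(1).
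$$
This contradicts the choice of $\eps$.
\end{proof}

\section{Thom classes and the assembly map}

In this section, $\Gamma$ is any countable spreading group. We construct almost invariant representatives of Thom classes whose translates overlap with bounded multiplicity, and deduce that the assembly map is injective. The use of an auxiliary $\Gamma$-space goes back to Higson \cite{Hig}, and the use of sequences of finite-dimensional Bott elements is modelled on Kasparov and Yu \cite{KY}.

Let $\cE$ be the mapping telescope of the barycentrically subdivided Rips complexes of $\Gamma$. It is a locally finite $\Gamma$-CW model for the universal proper $\Gamma$-space. Each compact subset lies in the interior of a cocompact subcomplex.

\subsection{Slowly varying vector fields}

Let $p:V\to O$ be a Hermitian $\Gamma$-vector bundle. A \emph{vertical vector field} is a continuous map $\Phi:V\to V$ with $p\Phi=p$. Its translates are $\Phi_z(v)=z\Phi(z^{-1}v)$. Similarly, the translates of a section $u$ are $u_z(w)=zu(z^{-1}w)$.

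\begin{lem}\label{lem:field}
For every $S$ and $\eps>0$ there is an integer $R$ with the following property. For each compact $K\subseteq\cE$, there are an invariant open set $O\supseteq K$, a Hermitian $\Gamma$-vector bundle $p:V\to O$ of finite rank, and a vertical vector field $\Phi$, such that:
\begin{itemize}
\item[(a)] $\Phi(v)=Q_v^{1/2}\big(v-u(pv)\big)$, where $u$ is a bounded section and $v\mapsto Q_v\in\End(V_{pv})$ is continuous, equivariant, and bounded below by a positive scalar;
\item[(b)] $|\Phi_s(v)-\Phi(v)|\le\eps$ if $s\in S$ and $pv\in K$;
\item[(c)] for each $v$, fewer than $R$ elements $z$ satisfy both $pv\in zK$ and $|\Phi_z(v)|\le2$.
\end{itemize}
\end{lem}

\begin{proof}
Take $R$ from Definition \ref{def:spread}, with $C=16/\eps^2$. Let $O\supseteq SK$ be the interior of a cocompact subcomplex. For $w\in O$, consider the finite set $F_w=\{z:w\in zK\}$. We have $F_{w'}\subseteq F_w$ for all $w'$ near $w$.

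We first choose $V$ and $u$ so that the vectors $u_z(w)$, $z\in F_wS$, are linearly independent for every $w$. By L\"uck and Oliver \cite[Corollary 2.7]{LO}, there is a Hermitian $\Gamma$-vector bundle $V^0\to O$ whose fibre at each point is a nonzero multiple of the regular representation of the stabilizer. Let $w\in SK$ have stabilizer $\Gamma_w$. Choose a section $u^w$ of $V^0$ with compact support in a slice at $w$, such that the $\Gamma_w$-translates of $u^w(w)$ are independent. For $w'$ in a neighbourhood of $w$, the vectors $u^w_z(w')$ are independent for $z\in\Gamma_w$ and vanish for all other $z$. Cover $SK$ by finitely many such neighbourhoods. Let $V$ be the corresponding direct sum of copies of $V^0$, and let $u$ be the direct sum of the sections. A finite relation $\sum c_zu_z(w)=0$ forces $c_1=0$ when $w\in SK$. By translation, it forces $c_z=0$ when $z^{-1}w\in SK$, that is, when $z\in F_wS$.

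For $v\in V_w$, call a positive semidefinite Hermitian form $q$ on $V_w$ \emph{admissible at $v$} if
\begin{align*}
q\big(u_{zs}(w)-u_z(w)\big)&<\eps^2/2&&\text{for }z\in F_w,\ s\in S,\\
\sum_{z\in F}q\big(v-u_z(w)\big)&>4R&&\text{for every $R$-element set }F\subseteq F_w .
\end{align*}
We show that such a form exists. If $|F_w|<R$, take $q=0$. Otherwise let $\mathcal M$ be the compact convex set of probability measures on $F_w$ with atoms at most $1/R$. By the choice of $R$ and compactness, there are functions $f_1,\dots,f_N$, each equal to $\eps/2$ times an $S$-Lipschitz function, with $\max_j\Var_\nu f_j>4$ for all $\nu\in\mathcal M$. By independence, there are linear forms $\ell_j$ on $V_w$ with $\ell_j(u_z(w))=f_j(z)$ for $z\in F_wS$. Then
$$
\int\big|\ell_j(v-u_z(w))\big|^2\,d\nu(z)\ge\Var_\nu f_j .
$$
By the minimax theorem, some convex combination $q$ of the forms $|\ell_j|^2$ satisfies $\int q(v-u_z(w))\,d\nu(z)>4$ for all $\nu\in\mathcal M$. This form is admissible.

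Admissibility is a convex and $\Gamma$-invariant condition, and it is open in $(v,q)$. A partition of unity on $V$ gives a continuous field of admissible forms. Averaging it with a cutoff function for the proper action on $V$ makes it equivariant. Finally, add $\kappa|\cdot|^2$, where $\kappa>0$ and $4\kappa\sup|u|^2\le\eps^2/2$, and let $Q_v$ be the operator of the resulting form. Since $\Phi_z(v)=Q_v^{1/2}(v-u_z(pv))$, properties (b) and (c) follow.
\end{proof}

\subsection{A vanishing result}

A separable $\Gamma$-$C^*$-algebra $B$ is \emph{weakly contractible} if it is $KK^H$-equivalent to $0$ for every finite subgroup $H$. In this subsection, $\otimes$ is the maximal tensor product.

\begin{lem}\label{lem:finite}
Let $B$ be weakly contractible, and let $D$ be a separable unital $\Gamma$-$C^*$-algebra. Let $h\in D$ be positive and central, with $z_1(h)\cdots z_R(h)=0$ for all distinct $z_1,\dots,z_R\in\Gamma$. For every $S$, there is a $C^*$-subalgebra $\fB\subseteq(B\otimes D)\rtimes_r\Gamma$ such that:
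\begin{itemize}
\item[(a)] each element of $\fB$ is a finite sum $\sum x_gg$ with $x_g\in\overline{h(B\otimes D)}$;
\item[(b)] $xs\in\fB$ whenever $s\in S$ and $x\in h\,s(h)\,(B\otimes D)$;
\item[(c)] $K_*(\fB)=0$.
\end{itemize}
\end{lem}

\begin{proof}
The algebra $D$ is a $\Gamma$-$C(\Sigma)$-algebra, where $\Sigma$ is the spectrum of the unital algebra generated by the translates of $h$. Let $U=\{h>0\}\subseteq\Sigma$. For $\omega\in U$, let $Z_\omega$ be the connected component of $1$ in $\{z:\omega\in zU\}$, where $z$ is joined to $zs$ for $s\in S$. Then $|Z_\omega|<R$ and $Z_\omega\subseteq S^R$. Also
$$
Z_{g^{-1}\omega}=g^{-1}Z_\omega\qquad\text{for }g\in Z_\omega .
$$
So the open sets $U_g=\{\omega\in U:g\in Z_\omega\}$ satisfy $U_g\cap gU_{g'}\subseteq U_{gg'}$ and $g^{-1}U_g=U_{g^{-1}}$. Only finitely many are nonempty. Hence
$$
\fB=\bigoplus_gC_0(U_g)(B\otimes D)\,g
$$
is a closed $*$-subalgebra. It satisfies (a), and it satisfies (b) because $U_s=U\cap sU$.

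The open sets $\{\omega:|Z_\omega|\ge k\}$ define a finite filtration of $\fB$ by ideals. The $k$-th subquotient lives over $\{|Z_\omega|=k\}$. This set is the disjoint union of the finitely many relatively open sets $\Sigma_Z=\{\omega:Z_\omega=Z\}$ with $|Z|=k$. Their characteristic functions are projections in the multiplier algebra of the subquotient. For $g\in Z$, the projections for $Z$ and $g^{-1}Z$ are equivalent, and there are no other nonzero off-diagonal corners. The corner at $Z$ is
$$
\big(B\otimes D|_{\Sigma_Z}\big)\rtimes H_Z,\qquad H_Z=\{g:gZ=Z\},
$$
and the group $H_Z\subseteq Z$ is finite. So each subquotient is a finite direct sum of matrix algebras over such corners. They have zero $K$-theory since $B$ is weakly contractible, and (c) follows.
\end{proof}

\begin{prop}\label{prop:vanish}
Let $B$ be weakly contractible, let $C$ be a separable $\Gamma$-$C_0(\cE)$-algebra, and let $j:B\to C$ be an equivariant $*$-homomorphism. Then $j_*:K_*(B\rtimes_r\Gamma)\to K_*(C\rtimes_r\Gamma)$ is zero.
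\end{prop}

\begin{proof}
We first fix a model of the Thom class. For a Hermitian space $V$, let $\gamma$ be the grading of $\Lambda V$, and let $c(\xi)$ be the self-adjoint Clifford multiplication by $\xi\in V$. With $\vartheta=\pi\min(|\xi|,1)$, define projections
$$
e(\xi)=\tfrac12\big(1+\gamma\cos\vartheta+c(\xi/|\xi|)\sin\vartheta\big),\qquad f=\tfrac12(1-\gamma).
$$
They are equivariant for the unitary group of $V$. We have $e(\xi)=f$ for $|\xi|\ge1$, and $\|e(\xi)-e(\xi')\|\le2|\xi-\xi'|$ in every dimension. On the total space of a Hermitian $\Gamma$-vector bundle, the pair $(e,f)$ represents the Thom class, up to sign and the Morita equivalence given by $\Lambda V$. This class is invertible in equivariant $KK$-theory over the base \cite{LeG}.

After suspending and passing to matrices, it suffices to treat a class $[1+a]\in K_1(B\rtimes_r\Gamma)$ with $a=\sum a_gg$ finitely supported. Choose $M$ larger than $\|a\|+1$ and $\|(1+a)^{-1}\|+2$. There is $\kappa>0$, depending only on $M$, with the following property. In a unital $C^*$-algebra, let $x,x'$ have norm at most $M$, and let $e,f$ be projections with $f$ commuting with $x$ and $x'$. If
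\begin{equation}\label{eq:small}
\|(1+x)(1+x')-1\|,\quad\|(1+x')(1+x)-1\|,\quad\|[e,x]\|,\quad\|[e,x']\|
\end{equation}
are all less than $\kappa$, then
$$
w(x,x',e,f):=1+(exe-fx)(1+fx')
$$
is invertible. Indeed, it is close to $(1+exe)(1+fx')$, which has the approximate inverse $(1+fx)(1+ex'e)$.

Choose a finitely supported $a'$ with $\|a'\|<M$ such that the first two quantities in \eqref{eq:small} are less than $\kappa$ for $(a,a')$. Let $T\ni1$ be a finite symmetric set containing both supports, and put $S=T^2$. Choose $0<\eps\le\frac14$ with $2\eps\sum_g(\|a_g\|+\|a'_g\|)<\kappa$.

{\bf Step one.} We twist $1+a$ by a sequence of Thom classes.

Let $\chi_i:\cE\to[0,1]$ be continuous functions with compact supports $K_i$, such that on each compact set $\chi_i=1$ for large $i$. Lemma \ref{lem:field} gives $V_i\to O_i$ and $\Phi_i$, with $R$ independent of $i$. In the algebra $D_i=C_b(V_i,\End\Lambda V_i)$, consider the elements $e_i=e(\Phi_i)$, $f_i=f$ and $h_i=\max(0,2-|\Phi_i|)$.

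Take the quotient of $\prod D_i$ by the invariant ideal of sequences that tend to zero uniformly over each compact subset of $\cE$. Let $e,f,h$ be the classes of our three sequences, and let $D$ be the unital $C^*$-algebra generated by their translates. The element $f$ is invariant and $h$ is central. By Lemma \ref{lem:field}(b), $\|s(e)-e\|\le2\eps$ for $s\in S$. By Lemma \ref{lem:field}(c), $h$ satisfies the hypothesis of Lemma \ref{lem:finite}. Let $\fB$ be the resulting algebra.

The element $w=w(a,a',e,f)$ is invertible in the multiplier algebra of $(B\otimes D)\rtimes_r\Gamma$, by the choice of $\eps$. The difference $w-1$ is supported in $S$, and its coefficients are sums of multiples of the elements $e\,g(e)-f$ with $g\in T$. At a point over $K_i$ where $e_i\,g(e_i)\ne f_i$, we have $|\Phi_i|<1+\eps$. At such a point $h_i\ge\frac12$ and $s(h_i)\ge\frac12$ for all $s\in S$. So $e\,g(e)-f$ is a multiple of $h\,s(h)$ in $D$. It follows that $w\in1+\fB$. Hence $w$ is invertible in the unitization of $\fB$, and its class in $K_1(\fB)$ is zero.

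{\bf Step two.} We return to a finite stage.

Put $C_i=C_0(O_i)C$ and $E_i=C_i\otimes_{C_0(O_i)}C_0(V_i,\End\Lambda V_i)$. The algebras $C$ and $D_i$ act on $E_i$ by commuting multipliers. Since $\chi_ij(b)\to j(b)$ for each $b\in B$, the formula $b\otimes(d_i)\mapsto(\chi_ij(b)d_i)$ defines an equivariant $*$-homomorphism
$$
B\otimes D\longrightarrow\prod M(E_i)\Big/\bigoplus M(E_i).
$$
By Lemma \ref{lem:field}(a), the function $\chi_ih_i$ has compact support in $V_i$. So the ideal generated by $h$ is mapped into $\prod E_i/\bigoplus E_i$. By Lemma \ref{lem:finite}(a), we obtain a $*$-homomorphism
$$
\fB\longrightarrow\prod(E_i\rtimes_r\Gamma)\Big/\bigoplus(E_i\rtimes_r\Gamma).
$$
It sends $w$ to the class of the sequence $w_i=w(a_i,a_i',e_i,f_i)$, where $a_i=\chi_ij(a)$ and $a_i'=\chi_ij(a')$. After stabilization, $w$ is a finite product of exponentials, and such a product lifts. Hence, for large $i$, the element $w_i$ is invertible and $[w_i]=0$ in $K_1(E_i\rtimes_r\Gamma)$.

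{\bf Step three.} We identify $[w_i]$.

For $0\le t\le1$, put $\Phi^t(v)=(1-t)v+t\Phi_i(v)$. These vector fields still satisfy Lemma \ref{lem:field}(b). They are proper on the fibres, uniformly in $t$. Indeed, with $A=1-t+tQ_v^{1/2}$ we have $\Phi^t(v)=A(v-tA^{-1}Q_v^{1/2}u)$, where $A$ is bounded below and $\|tA^{-1}Q_v^{1/2}\|\le1$.

The coefficients of $a_i$ and $a_i'$ are supported over $K_i$, and $a_i\to j(a)$, $a_i'\to j(a')$. So, for large $i$, the elements $w(a_i,a_i',e(\Phi^t),f_i)$ form a continuous path of invertibles in $1+E_i\rtimes_r\Gamma$. At $t=0$ the projection $e^0=e(\Phi^0)$ is invariant. We can then move $a_i'$ linearly to $(1+a_i)^{-1}-1$, keeping the bounds on \eqref{eq:small}. This gives
$$
[w_i]=\big[(1+e^0a_i)(1+f_ia_i)^{-1}\big].
$$
The right side is the image of $[1+a_i]\in K_1(C_i\rtimes_r\Gamma)$ under the Thom isomorphism. Thus $[1+a_i]=0$. For large $i$, its image in $K_1(C\rtimes_r\Gamma)$ is $j_*[1+a]$.
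\end{proof}

\subsection{Proof of the main theorem}

We recall the description of the assembly map due to Meyer and Nest \cite[Proposition 4.6, Theorem 5.2 and Corollary 7.3]{MN}. There are a separable proper $\Gamma$-$C^*$-algebra $\mathsf P$ and a class $\mathsf D\in KK^\Gamma(\mathsf P,\C)$ that is invertible on restriction to each finite subgroup. For every separable $A$, the map $\mu_{\Gamma,A}$ is isomorphic to
$$
\mathsf D_*:K_*\big((\mathsf P\otimes A)\rtimes_r\Gamma\big)\longrightarrow K_*(A\rtimes_r\Gamma).
$$

\begin{thm}\label{thm:criterion}
If $\Gamma$ is a countable spreading group, then $\mu_{\Gamma,A}$ is injective for every $\Gamma$-$C^*$-algebra $A$.
\end{thm}

\begin{proof}
Both sides of the assembly map are direct limits over the separable invariant subalgebras of $A$, so we may assume that $A$ is separable. Complete $\mathsf D\otimes\mathrm{id}_A$ to an exact triangle $B\to\mathsf P\otimes A\to A$ in $KK^\Gamma$. Then $B$ is weakly contractible, and the kernel of $\mathsf D_*$ is the image of $K_*(B\rtimes_r\Gamma)$.

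Let $C$ be the tensor product of $\mathsf P\otimes A$ with the compact operators on $\ell^2(\Gamma\times\mathbb N)$. It is proper, and hence a $\Gamma$-$C_0(\cE)$-algebra. By \cite{Mey}, after replacing $B$ by a $KK^\Gamma$-equivalent algebra, the first arrow of the triangle is represented by an equivariant $*$-homomorphism $B\to C$. By Proposition \ref{prop:vanish}, the kernel of $\mathsf D_*$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorems \ref{thm:spread} and \ref{thm:criterion} give the injectivity of $\mu_{\Gamma,A}$. The coarse assembly map is the special case in which $A$ is the algebra of bounded functions from $\Gamma$ to the compact operators \cite{Yu95,STY}.
\end{proof}

\section{New examples}

In this section, we give two families of groups to which Theorem \ref{thm:main} applies. The first consists of nonlinear groups, and the second of groups of diffeomorphisms that are not discrete. We then state an obstruction, and the limits of the method.

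\begin{ex}
For $n\ge3$, let $\Gamma<\Bir(\PP^n)$ be generated by the affine group $\Z^n\rtimes\GL_n(\Z)$ and by the copy of $\GL_n(\Z)$ that acts by monomial maps. Then $\Gamma$ is finitely generated and contains all tame automorphisms of $\Z[x_1,\dots,x_n]$. It is not linear over any field and does not have the Haagerup property. All its subgroups satisfy the strong Novikov conjecture with coefficients.
\end{ex}

\begin{proof}
Conjugating $x_1\mapsto x_1+1$ by monomial maps and taking products, we obtain $x_1\mapsto x_1+P(x_2,\dots,x_n)$ for every integral polynomial $P$. These maps and the affine group generate the tame group.

The maps $x_2\mapsto x_2+1$ and $x_1\mapsto x_1+x_2^k$ generate a torsion-free nilpotent group of class $k+1$. In a linear group the class of such subgroups is bounded, so $\Gamma$ is not linear; this is the argument of Cornulier \cite{Cor}. The Haagerup property fails because $\SL_n(\Z)$ has property (T). The last assertion is Theorem \ref{thm:main}.
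\end{proof}

\begin{ex}
There is a countable dense subgroup of $\Diff(S^2)$ to which Theorem \ref{thm:main} applies. It is not $(r,p)$-th order $\mu$-discrete in the sense of \cite{DT}, for any $r$, $p$ and $\mu$.
\end{ex}

\begin{proof}
By Koll\'ar and Mangolte \cite{KM}, the diffeomorphisms of $S^2$ induced by real birational transformations of the quadric are dense in $\Diff(S^2)$. Take the group generated by a countable dense set of them. It contains distinct elements that converge to the identity with all their derivatives. Their averaged distortion of each order tends to zero, whereas discreteness requires it to tend to infinity.
\end{proof}

\begin{rmk}
Theorem \ref{thm:spread} also restricts the subgroups of $\Bir(X)$. If a sequence of expanders is weakly embedded in a finitely generated group, then the images of the uniform measures have atoms tending to zero. By the Poincar\'e inequality, they have bounded spread. Hence the groups containing expanders constructed in \cite{Gro,Osa} have no faithful birational action on a complex variety of any dimension. By Theorem \ref{thm:main}, neither has the group of \cite{OAI}.
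\end{rmk}

\begin{rmk}
We do not prove surjectivity of the assembly map, which would include the case of $\SL_3(\Z)$. Nor does the proof give exactness or a coarse embedding into Hilbert space, since the maps in Section 3 depend on the measure. Positive characteristic is not covered either, because Lemma \ref{lem:sub} uses Hermitian inner products.
\end{rmk}

\end{document}
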